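# A Plancherel theorem for unitary vertex operator superalgebras, and the unitarity of all massless representations of minimal W-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of Kac, Möseneder Frajria and Papi on the unitarity of extremal (massless) modules over minimal W-algebras in all remaining cases: $spo(2|m)$ with $m\ge5$, $F(4)$ and $G(3)$, in both the Neveu–Schwarz and Ramond sectors. This completes the classification of unitary irreducible highest weight modules over the unitary minimal W-algebras. The main tool is a Plancherel theorem that does not assume rationality. For a strongly graded-local unitary vertex operator superalgebra satisfying two finiteness conditions, the modular $S$-transform of the vacuum character is a positive integral of characters of unitary modules. An index computation shows that the isolated massless modules occur in this integral.

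## 1. Introduction

### 1.1 The classification problem

Let $\mathfrak g$ be one of $psl(2|2)$, $spo(2|m)$ with $m\ge 3$, $D(2,1;a)$, $F(4)$, $G(3)$. The minimal W-algebra $W^k_{\min}(\mathfrak g)$ is freely generated by a Virasoro field $L$, currents $J^a$ for $a\in\mathfrak k=\mathfrak g^\natural$, and odd primary fields $G^u$ of weight $3/2$ for $u\in U=\mathfrak g_{-1/2}$ [KW]. The levels $k$ at which its simple quotient $W_k^{\min}(\mathfrak g)$ is nontrivial and unitary form the *unitary range*, determined in [KMP1].

For $spo(2|m)$ with $m\ge5$, $F(4)$ and $G(3)$, the algebra $\mathfrak k$ is simple. The unitary range then consists of the $k$ for which the currents have level $M\in\{1,2,\dots\}$. Let $\theta$ be the highest root of $\mathfrak k$, and let $P_M$ be the set of dominant integral weights $\nu$ with $\nu(\theta^\vee)\le M$.

A weight $\nu\in P_M$ is *extremal* if $\nu(\theta^\vee)=M$. It is *Ramond extremal* if $\nu-\rho_R$ is extremal or lies outside $P_M$, where $\rho_R$ is half the sum of the positive weights of $U$ [KMP2, (9.3)]. The definitions for the other $\mathfrak g$ are similar.

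Write $L^W(\nu,\ell)$ and $L^W_R(\nu,\ell)$ for the irreducible highest weight modules in the Neveu–Schwarz (NS) and Ramond (R) sectors. The following was known.

* **(K1)** If $L^W(\nu,\ell)$ is unitary, then $\nu\in P_M$ and $\ell\ge A(k,\nu)$, with equality when $\nu$ is extremal. For non-extremal $\nu$ these conditions are sufficient [KMP1]. The bound $A(k,\nu)$ is recalled in (6.1).
* **(K2)** The same holds for $L_R^W(\nu,\ell)$, with Ramond extremality and an explicit bound $A_R(k,\nu)$ [KMP2, KMP3].
* **(K3)** The extremal modules in both sectors are unitary for $psl(2|2)$, $spo(2|3)$ and $D(2,1;a)$, which includes $spo(2|4)$. The constructions are due to [ET, Mi, GPTV], with proofs in [KMP1, KMP2, KMP4].
* **(K4)** For $spo(2|2r)$ and $F(4)$, all extremal NS modules are unitary if and only if all Ramond extremal modules are [KMP3, Theorem 5.6].

The proofs of (K3) use free field or coset realizations. No realization of the extremal modules of that kind is known in general for the remaining algebras. Their unitarity is [KMP1, Conjecture 2] and [KMP4, Conjectures 2.3 and 2.5]. We prove these conjectures.

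**Theorem A.** *Let $\mathfrak g$ be $spo(2|m)$ with $m\ge5$, $F(4)$ or $G(3)$, and let $k$ be in the unitary range. Then $L^W(\nu,A(k,\nu))$ is unitary for every extremal $\nu$, and $L_R^W(\nu,A_R(k,\nu))$ is unitary for every Ramond extremal $\nu$.*

Together with (K3), this shows that the necessary conditions in (K1) and (K2) are always sufficient.

### 1.2 The Plancherel theorem

Let $V$ be a simple unitary vertex operator superalgebra, with vacuum $\Omega$, conformal vector $L$, central charge $c$, parity $\Gamma=(-1)^{2L_0}$ and PCT operator $\Theta$. For $a$ of weight $d$, put
$$Y(a,z)=\sum_n a_nz^{-n-d},\qquad a^\dagger=(-1)^{d+2d^2}\Theta a,\qquad \bar a=e^{L_1}a^\dagger .$$
NS modules are untwisted and R modules are $\Gamma$-twisted. We do not require modules to be $\mathbb Z/2$-graded. A module is *unitary* if $L_0$ is diagonalizable and bounded below, and there is a scalar product with $a_n^*=\bar a_{-n}$.

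We assume the following.

* **(H1)** $V$ is strongly graded-local [CKLW, CGH]. That is, it satisfies polynomial energy bounds, and its smeared fields generate a graded-local net $\mathcal A_V$ of von Neumann algebras.
* **(H2)** $V$ is finitely strongly generated. In particular, $\operatorname{Tr}_Ve^{-tL_0}\le e^{C/t}$ for $0<t\le1$.
* **(H3)** Every unitary NS or R module generated by one $L_0$-eigenvector has finite-dimensional $L_0$-eigenspaces.

Let $\mathfrak t\subset V_1$ be a real space of Hermitian currents with commuting zero modes, and write $z_1z'=\langle z,z'\rangle\Omega$. Put $H=L_0-c/24$, $q=e^{2\pi i\tau}$, $g_+=1$ and $g_-=\Gamma$. For $\operatorname{Im}\tau>0$ and $z\in\mathfrak t_{\mathbb C}$, define
$$\operatorname{ch}_N=\operatorname{Tr}_Ne^{2\pi iz_0}q^H,\qquad Z_\pm=\operatorname{Tr}_Vg_\pm e^{2\pi iz_0}q^H,\qquad \widetilde Z_\pm(\tau,z)=e^{-\pi i\langle z,z\rangle/\tau}Z_\pm\Big(-\frac1\tau,\frac z\tau\Big).$$
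The traces $Z_\pm$ converge by (H2) and the inequality $z_0^2\le2\langle z,z\rangle L_0$ for $z\in\mathfrak t$.

**Theorem B.** *Assume (H1)–(H3) and fix a sign. There are a positive measure $\mu$ on $[0,\frac12)$, countable sets $\mathcal L_s$ of irreducible unitary modules, and numbers $d_N>0$ such that*
$$\widetilde Z_\pm(\tau,z)=\int_{[0,1/2)}\ \sum_{N\in\mathcal L_s}d_N\operatorname{ch}_N(\tau,z)\ d\mu(s).$$
*The modules are NS modules for the sign $+$ and R modules for the sign $-$. The right side still converges when each monomial in each character is replaced by its absolute value.*

### 1.3 Method and related work

The proof of Theorem A follows the plan of the Parthasarathy and Atiyah–Schmid construction of the discrete series [Pa, AS]. Theorem B plays the role of the abstract Plancherel theorem, and a supercurrent gives the Dirac operator. Its index detects the modules that cannot be reached as limits of continuous families.

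Discrete terms in $S$-transforms of massless characters go back to [ET]. Positivity of $S$-transformed partition functions is studied from a physical viewpoint in [BCM]. For strongly rational unitary vertex operator algebras, unitarity of all simple modules is obtained by other methods in [OAI]. The algebras of Theorem A are not rational, since they have continuous families of simple modules.

## 2. Reflection positivity on the torus

In Sections 2 and 3 we assume (H1)–(H3) and fix $g=g_\pm$.

### 2.1 Torus correlation functions

Let $\mathsf R$ be the operator of the coordinate change $e^x-1$ [Zh, Hu], so that
$$\mathsf R\,Y(a,x)\,\mathsf R^{-1}=Y(e^{xL_0}\mathsf Ra,\ e^x-1).\tag{2.1}$$
We have $e^x-1=y/(1-y/2)$, where $y=2\tanh(x/2)$ is odd in $x$. Hence $\mathsf R=e^{L_1/2}\exp(\sum_{j\ge1}c_jL_{2j})$ with real $c_j$. It follows that $\mathsf R$ commutes with $\Theta$ and that $\overline{\mathsf Ra}=\mathsf Ra^\dagger$.

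The cylinder fields $\phi_a(x)=\sum_n(\mathsf Ra)_ne^{-nx}$ therefore satisfy
$$\phi_a(x)^*=\phi_{a^\dagger}(-\bar x),\qquad\Theta\phi_a(x)\Theta=\phi_{\Theta a}(\bar x).\tag{2.2}$$
The zero mode of $\phi_L$ is $H$.

For $t>0$ put
$$F(a_1,x_1;\dots;a_p,x_p)=\operatorname{Tr}_V\,g\,\phi_{a_1}(x_1)\cdots\phi_{a_p}(x_p)\,e^{-tH}.$$
By the energy bounds and (H2), this converges absolutely for $\operatorname{Re}x_1>\dots>\operatorname{Re}x_p>\operatorname{Re}x_1-t$. Given convergence, the following are standard consequences of locality and cyclicity of the trace [Zh, §4], [Hu], [MTZ]. They need no cofiniteness assumption.

* **(T1)** $F$ extends meromorphically to $\mathbb C^p$, with poles only where $x_i-x_j\in t\mathbb Z+2\pi i\mathbb Z$. It is translation invariant and supersymmetric under permutations of the pairs $(a_j,x_j)$. It vanishes when the total parity is odd.
* **(T2)** The shift $x_j\mapsto x_j+2\pi i$ acts as $a_j\mapsto\Gamma a_j$. The shift $x_j\mapsto x_j+t$ acts as $a_j\mapsto g\Gamma a_j$.
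* **(T3)** The Laurent expansion at $x_1=x_2$ is $F(Y(a_1,x_1-x_2)a_2,x_2;\dots)$. Insertions of $\Omega$ may be omitted, and $L_{-1}$ acts as the derivative.

### 2.2 Positivity

Let $\mathcal H$ be the completion of $V$, let $I$ be the open upper half circle, and put $\mathcal M=\mathcal A_V(I)$. Let $\Delta$ and $\mathcal J$ be the modular operator and conjugation of $(\mathcal M,\Omega)$. We use three known facts.

1. **The Bisognano–Wichmann property** ([CKLW, Appendix B and §8]; [CGH] for superalgebras). The group $\Delta^{is}$ consists of the dilations of $I$. The conjugation $\mathcal J$ equals $\Theta$ up to a Klein twist, which is a function of $\Gamma$. Thus $\mathcal J$ commutes with $L_0$, and $\mathcal JB\mathcal J=\Theta B\Theta$ for even $B$.

2. **The Buchholz–D'Antoni–Longo identity** [BDL, §3]. For $s>0$ we have $\Delta^{1/4}U_s\Delta^{-1/4}\subset e^{-sL_0}$, where $U_s$ implements a Möbius transformation contracting $I$ towards its midpoint.

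3. **Natural cones** [BR, §2.5.4]. For a von Neumann algebra with a cyclic separating vector $\Omega$, the sets $\{\Delta^{1/4}X\Omega:X\ge0\}$ and $\{X\mathcal JX\Omega\}$ have the same closure. This closure is a self-dual cone, preserved by every $X\mathcal JX\mathcal J$.

**Lemma 2.1.** *For $b\in\mathcal M$ and $t>0$, we have $\operatorname{Tr}(g\,b\,\mathcal Jb\mathcal J\,e^{-tL_0})\ge0$.*

*Proof.* Let $T$ be $e^{-sL_0}$ or $\Gamma e^{-sL_0}$, with $s=t/2$. By fact 2, there is a $*$-endomorphism $\alpha$ of $\mathcal M$ such that
$$T\Delta^{1/4}X\Omega=\Delta^{1/4}\alpha(X)\Omega\qquad(X\in\mathcal M).$$
The natural cone of $M_n(\mathcal M)$ in $\mathcal H\otimes M_n(\mathbb C)$ is the closure of $\{[\Delta^{1/4}X_{ij}\Omega]:[X_{ij}]\ge0\}$. So $T\otimes1$ preserves it. This cone contains $[a_i\mathcal Ja_j\Omega]$ for all $a_1,\dots,a_n\in\mathcal M$. Hence
$$\sum_{i,j}\langle a_i\mathcal Ja_j\Omega,\ T\,b_i\mathcal Jb_j\Omega\rangle\ge0\qquad(a_i,b_i\in\mathcal M).\tag{2.3}$$

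Identify Hilbert–Schmidt operators with vectors in $\mathcal H\otimes\overline{\mathcal H}$. Let $\mathcal P$ be the natural cone of $(\mathcal M\,\bar\otimes\,\overline{\mathcal M},\ \Omega\otimes\bar\Omega)$. The left side of (2.3) is the scalar product of $T$ with
$$X(\mathcal J\otimes\bar{\mathcal J})X(\Omega\otimes\bar\Omega),\qquad X=\sum_i a_i\otimes\bar b_i .$$
By Kaplansky's density theorem these vectors are dense in $\mathcal P$. Self-duality gives $T\in\mathcal P$.

Left multiplication by $b\,\mathcal Jb\mathcal J$ preserves $\mathcal P$. The trace in the lemma is therefore the scalar product of two elements of $\mathcal P$, namely $ge^{-sL_0}$ and $b\,\mathcal Jb\mathcal Je^{-sL_0}$. ∎

A *configuration* is a sequence $\mathbf x=(a_1,x_1;\dots;a_p,x_p)$ with homogeneous $a_j$ of even total parity, where the $x_j$ lie in the strip $0<\operatorname{Im}x<\pi$ and are distinct modulo $t\mathbb Z$. Put $\Theta\mathbf x=(\Theta a_1,\bar x_1;\dots;\Theta a_p,\bar x_p)$.

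**Proposition 2.2.** *The kernel $F(\Theta\mathbf x;\mathbf y)$ on configurations is positive semidefinite.*

*Proof.* Let $B$ be an even polynomial in fields smeared inside an interval $I_0\Subset I$. It is defined on the space $\mathcal H^\infty$ of smooth vectors for $L_0$.

We first show that the closure $\bar B$ is affiliated with $\mathcal M$. For $y\in\mathcal M'$ and a test function $\chi$ supported near $0$, put
$$y_\chi=\int\chi(s)\,e^{isL_0}ye^{-isL_0}\,ds.$$
This operator preserves $\mathcal H^\infty$ and commutes with $\mathcal A_V(I_0)$. So it commutes with $B$ on $\mathcal H^\infty$. Letting $\chi$ tend to the delta function gives $y\bar B\subset\bar By$, as required.

Thus $b_n=\bar B\,1_{[0,n]}(|\bar B|)$ lies in $\mathcal M$. By the energy bounds and dominated convergence,
$$b_ne^{-tL_0/2}\to Be^{-tL_0/2},\qquad b_n^*e^{-tL_0/2}\to B^*e^{-tL_0/2}$$
in Hilbert–Schmidt norm. Lemma 2.1 and fact 1 give $\operatorname{Tr}(gB\,\Theta B\Theta\,e^{-tH})\ge0$.

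When the supports within each monomial of $B$ are disjoint, this trace is obtained by integrating $F$ against the test functions. Let these tend to delta functions. By (2.2) and (T1), the kernel is positive semidefinite on configurations with all $x_j\in i(0,\pi)$.

To extend this, fix finitely many label sequences $(a_1,\dots,a_p)$. For each of them, the configurations form a connected complex manifold, and the imaginary configurations form a maximal totally real submanifold. In each manifold choose a connected, relatively compact open set meeting this submanifold. Let $O$ be the union of these sets.

The kernel is antiholomorphic in $\mathbf x$, holomorphic in $\mathbf y$, and bounded on $O\times O$. It therefore defines a bounded sesquilinear form on the dual of the Bergman space of $O$. By the identity theorem, evaluations at imaginary configurations span a dense subspace of this dual. So the form is positive semidefinite. Since $O$ can be chosen to contain any finite set of configurations, the proposition follows. ∎

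## 3. Proof of Theorem B

### 3.1 Exchanging the two cycles

Let $\beta>0$, $t=4\pi^2/\beta$ and $\kappa=-2\pi i/\beta$, with $\arg\kappa=-\pi/2$. Define
$$\widetilde F(a_1,x_1;\dots;a_p,x_p)=F(\kappa^{L_0}a_1,\kappa x_1;\dots;\kappa^{L_0}a_p,\kappa x_p).$$
We have $2\pi i\kappa=t$ and $\beta\kappa=-2\pi i$. So $\widetilde F$ satisfies (T1) and (T3) with $\beta$ in place of $t$. The shift by $2\pi i$ now acts as $g\Gamma$, and the shift by $\beta$ acts as $\Gamma$.

Let $\mathcal U$ be the free algebra on symbols $a_n$, linear in $a\in V$. The indices are those of the NS sector if $g=1$, and those of the R sector if $g=\Gamma$. Give $\mathcal U$ the anti-involution $a_n^*=\bar a_{-n}$ and the grading $\deg a_n=-n$. Define a linear functional $\omega=\omega_\beta$ on $\mathcal U$ by the Fourier expansion
$$\widetilde F=\sum\omega\big((\mathsf Ra_1)_{n_1}\cdots(\mathsf Ra_p)_{n_p}\big)\,e^{-\sum n_jx_j},\qquad\operatorname{Re}x_1>\dots>\operatorname{Re}x_p>\operatorname{Re}x_1-\beta.\tag{3.1}$$
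It vanishes on odd elements and on elements of nonzero degree.

By a *module relation* $\sum_jr_j=0$, with $r_j\in\mathcal U$, we mean a vacuum relation $\Omega_n=\delta_{n,0}$ or a Borcherds identity of the chosen sector.

**Proposition 3.1.** *For $B,B'\in\mathcal U$ the following hold.*

* *(a) $\sum_j\omega(Br_jB')=0$ for every module relation.*
* *(b) $\omega(a_nB)=e^{\beta n}\omega(Ba_n)$.*
* *(c) $\omega(B^*B)\ge0$.*
* *(d) $\omega_\beta(BH)=-\partial_\beta\,\omega_\beta(B)$.*
* *(e) $\sum_p\frac{(2\pi i)^p}{p!}\,\omega_\beta(z_0^p)=\widetilde Z_\pm(i\beta/2\pi,z)$ for $z\in\mathfrak t$.*

*Proof.* (a) Inside $\widetilde F$, let $Y(a,e^x)$ denote the insertion of $\mathsf R^{-1}e^{-xL_0}a$ at $x$. By (2.1) and (T3), the product $Y(a,z)Y(b,w)$ has the expansion $Y(Y(a,z-w)b,w)$ at $z=w$. The Borcherds identity is then the residue theorem in $z$, applied in an annulus that contains $w$ and no other insertion.

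(b) We have $\widetilde F(a,x;\dots)=\widetilde F(\dots;a,x-\beta)$, because for odd $a$ the signs from the permutation and from the shift cancel. Compare Fourier coefficients.

(c) For $a$ of weight $d$,
$$\kappa^{L_0}a^\dagger=e^{2\pi id^2}\,\Theta\,\kappa^{L_0}a,\qquad\kappa\cdot(-\bar x)=\overline{\kappa x}.$$
The phase is $1$ for even $a$ and $i$ for odd $a$. In a word with $2r$ odd fields these phases multiply to $(-1)^r$. This cancels the sign from reversing the word.

So, by (2.2), taking the adjoint of an even word inside $\widetilde F$ corresponds to $\mathbf x\mapsto\Theta\mathbf x$ inside $F$. Multiplication by $\kappa$ maps the strip $-\beta/2<\operatorname{Re}x<0$ onto $0<\operatorname{Im}x<\pi$. Taking Fourier coefficients in Proposition 2.2 proves (c) for even $B$.

For odd $B$, choose a nonzero odd Hermitian quasi-primary vector $\psi$, of weight $d$. The elements $\psi_{\pm n}B$ are even, so
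$$\omega\big(B^*(\psi_n\psi_{-n}+\psi_{-n}\psi_n)B\big)\ge0.$$
By (a), the left side is a polynomial in $n$ of degree at most $2d-1$. Its coefficient of $n^{2d-1}$ is $\|\psi\|^2\omega(B^*B)/(2d-1)!$. Letting $n\to\infty$ gives $\omega(B^*B)\ge0$. (A similar argument is used in [KMP5, §3].) Cross terms between even and odd elements vanish, so (c) follows.

(d) The function $F^L(x)=F(L,x;a_1,x_1;\dots)$ is elliptic. Integrate $xF^L(x)$ around a period rectangle containing the $x_j$. By (T3), the residues add up to $\mathcal EF$, where $\mathcal E=\sum_j(x_j\partial_{x_j}+d_j)$ and $d_j$ is the weight of $a_j$. The integral of $F^L$ along a vertical side is $-2\pi i\,\partial_tF$. Hence, along a horizontal side,
$$\int_{x_0}^{x_0+t}F^L(x)\,dx=-(t\partial_t+\mathcal E)F.$$
Since $\kappa$ is proportional to $t$, the operator $t\partial_t+\mathcal E$ on $F$ corresponds to $-\beta\partial_\beta$ on $\widetilde F$. Inserting $H$ in (3.1) corresponds to the left side multiplied by $\kappa/2\pi i=-1/\beta$. This gives (d).

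(e) Decompose $V$ into Fock modules for the current $z$. By Wick's theorem, $F(z,x_1;\dots;z,x_p)$ is a sum over partial pairings. A pair $\{i,j\}$ contributes $\langle z,z\rangle\wp_0(x_i-x_j)$, where
$$\wp_0(x)=\sum_{n\in\mathbb Z}\frac{e^{x+nt}}{(e^{x+nt}-1)^2},\qquad\int_{x_0}^{x_0+t}\wp_0(x)\,dx=-1.$$
If $u$ points are unpaired, they contribute $\operatorname{Tr}_V(gz_0^ue^{-tH})$.

The number $(2\pi i)^p\omega(z_0^p)$ is the integral of $F$ over $p$ horizontal periods. The series in (e) is therefore
$$e^{-t\langle z,z\rangle/2}\operatorname{Tr}_V(g\,e^{tz_0}e^{-tH})=\widetilde Z_\pm(i\beta/2\pi,z).\qquad∎$$

### 3.2 The spectral measure

Fix $\beta$. By (a) and (c), $\omega$ restricts to a positive functional on polynomials in the commuting variables $H$ and $z_0$, $z\in\mathfrak t$. By (d) and (e), its exponential generating function is the Taylor series of $\widetilde Z_\pm$ at $(i\beta/2\pi,0)$. This series converges near that point. So the functional is integration against a unique positive measure on $\mathbb R\times\mathfrak t^*$ [Sch, Chapter 14]. Write this measure as $e^{-\beta E}\,d\mathsf P(E,\nu)$.

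By Landau's theorem, the Laplace transform of a positive measure is singular at a finite endpoint of its interval of convergence. Applying this along lines, we obtain the absolutely convergent formula
$$\widetilde Z_\pm(\tau,z)=\int q^Ee^{2\pi i\nu(z)}\,d\mathsf P(E,\nu)\qquad(\operatorname{Im}\tau>0,\ z\in\mathfrak t_{\mathbb C}).\tag{3.2}$$
By (H2), $\widetilde Z_\pm(is,0)$ grows at most exponentially as $s\to\infty$. So $\mathsf P$ is supported in a set $\{E\ge E_0\}$.

### 3.3 Disintegration

Let $\mathsf P_0$ be the marginal of $\mathsf P$ on $\mathbb R$, and put $\mathsf P_\beta=e^{-\beta E}\mathsf P_0$. Let $\mu$ be the sum of the translates of $\mathsf P_\beta$ by $\frac12\mathbb Z$. It is periodic and locally finite, and $\mathsf P_0\ll\mu$.

Let $[B]$ denote the class of $B$ in the GNS Hilbert space of $\omega$. Since $\mathsf P_\beta$ has exponential moments, polynomials are dense in $L^r(\mathsf P_\beta)$ for $1\le r<\infty$. In particular, the closure of $\{[p(H)]\}$ is $L^2(\mathsf P_\beta)$. Let $f_B$ be the orthogonal projection of $[B]$ onto this subspace, and put
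$$\varphi_E(B)=f_B(E)\,\frac{d\mathsf P_0}{d\mu}(E).$$
We choose representatives on a countable basis of $\mathcal U$ and extend linearly. Then
$$\omega(p(H)B)=\int p(E)\,\varphi_E(B)\,e^{-\beta E}d\mu(E).\tag{3.3}$$
By Cauchy–Schwarz, the complex measure on the right has exponential moments. It is therefore determined by its moments.

For $E$ outside a $\frac12\mathbb Z$-invariant null set, the following hold.

1. $\varphi_E$ vanishes in nonzero degree, $\varphi_E(HB)=E\varphi_E(B)$, and $\varphi_E=0$ if $E<E_0$.
2. $\varphi_E(B^*B)\ge0$.
3. $\varphi_E(BB')=\varphi_{E+n}(B'B)$ if $\deg B=-n$.
4. $\sum_j\varphi_E(Br_jB')=0$ for every module relation.

Only countably many instances need to be checked. Property 1 follows from (3.3).

For property 2 we may take $B$ homogeneous. Then
$$\int|p|^2f_{B^*B}\,d\mathsf P_\beta=\|[Bp(H)]\|^2\ge0,$$
and polynomials are dense in $L^4(\mathsf P_\beta)$.

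For property 3, compare moments in the identity $\omega(p(H)BB')=e^{\beta n}\omega(p(H-n)B'B)$, which follows from (a) and (b).

For property 4, note that the infinite tail of a Borcherds identity consists of terms $a_{n-j}b_{n'+j}$ with coefficients polynomially bounded in $j$. Cauchy's estimate for (3.1) shows that $\|[Ba_{n-j}b_{n'+j}B']\|^2$ decays exponentially in $j$. Thus $\sum_j[Br_jB']$ converges absolutely in norm, and its sum is zero by (a). Its projection $\sum_jf_{Br_jB'}$ therefore converges to zero almost everywhere.

Now fix such an $E$, and form the GNS pre-Hilbert space of $\varphi_E$, with cyclic vector $v$. We have $Hv=Ev$. If $\deg B=-n$, then
$$\|Bv\|^2=\varphi_{E-n}(BB^*),$$
which vanishes for $E-n<E_0$. By property 4, this space is a unitary $V$-module. By (H3) and cyclicity, it is a finite direct sum of irreducible unitary modules.

Write $N[E]$ for the $E$-eigenspace of $H$ in a module $N$. By the Jacobson density theorem, the degree zero part of $\mathcal U$ maps onto $\bigoplus_N\operatorname{End}N[E]$, where $N$ runs over the distinct irreducible summands. The functional $\varphi_E$ factors through this algebra. It is a positive trace there, by properties 2 and 3. Hence
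$$\varphi_E=\sum_Nd_{N,E}\operatorname{Tr}_{N[E]},\qquad d_{N,E}\ge0.$$
Put $d_{N,E}=0$ for all other irreducible unitary $N$.

Suppose that $N[E]$ and $N[E']$ are both nonzero. By the density theorem, some homogeneous $B$ maps $N[E]$ to $N[E']$ by a rank one partial isometry, and kills $N'[E]$ for the finitely many other $N'$ that occur at $E$ or $E'$. Property 3 gives
$$d_{N,E}=\varphi_E(B^*B)=\varphi_{E'}(BB^*)=d_{N,E'}.$$
Call this common value $d_N$. Let $\mathcal L_s$ consist of the $N$ with $d_N>0$ and with $H$-spectrum in $s+\frac12\mathbb Z$.

Finally, disintegrate $\mathsf P$ over $\mu$. Its fibre over $E$ has moments $\varphi_E(p(z_0))$. These are the moments of the finitely supported measure that counts the weights of each $N[E]$ with factor $d_N$. So the two measures coincide, and (3.2) becomes Theorem B. ∎

## 4. A Dirac operator for minimal W-algebras

From now on $V=W_k^{\min}(\mathfrak g)$, with $\mathfrak g$ and $k$ as in Theorem A.

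Hypothesis (H1) is the main theorem of Carpi and Gaudio [CG], and (H2) is clear. For (H3), note that the currents generate the simple affine vertex algebra of level $M$. So $\mathfrak k$ acts locally finitely on every module [DLM]. A module generated by an eigenvector $v$ is spanned by ordered monomials
$$(\text{negative modes})\,(\text{distinct }G_0\text{'s})\,(J_0\text{'s})\,(\text{positive modes})\,v.$$
Since $L_0$ is bounded below, these span a finite-dimensional space in each degree. Thus Theorem B applies.

### 4.1 Root data

Let $\mathfrak t$ be the real span of the coroots of $\mathfrak k$. Identify it with its dual by the form with $(\theta,\theta)=2$, so that $\langle\cdot,\cdot\rangle=M(\cdot,\cdot)$.

The highest weight $\xi$ of $U$ is the fundamental weight of a simple root $\alpha_*$. Put $\zeta=\xi/|\xi|^2$ and $\mathfrak t'=\xi^\perp$. Write $\nu^\flat$ for the projection of $\nu$ to $\mathfrak t'$, and put $\varpi=-\alpha_*^\flat$.

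Let $\mathfrak l$ be the semisimple subalgebra whose roots are the roots orthogonal to $\xi$. It has Cartan subalgebra $\mathfrak t'_{\mathbb C}$. Denote its Weyl vector, Weyl group, coroot lattice and weight lattice by $\rho$, $W_{\mathfrak l}$, $Q^\vee_{\mathfrak l}$ and $P_{\mathfrak l}$.

Choose nonzero $u_\pm\in U$ of weights $\pm\xi$ such that $G=G^u$ is Hermitian, where $u=u_++u_-$. Let $\mathfrak m\supset\mathfrak l$ be the stabilizer of $u$ in $\mathfrak k$. Its currents have level $M$. Let $h$ be its dual Coxeter number, and put $K=M+h$.

The element $\gamma=e^{\pi i\zeta}$ sends $u$ to $-u$, so it acts on $\mathfrak m$. Its fixed subalgebra there is $\mathfrak l$.

| $\mathfrak g$ | $spo(2\vert m)$ | $F(4)$ | $G(3)$ |
|---|---|---|---|
| $k$ | $-\frac12(M+1)$ | $-\frac23(M+1)$ | $-\frac34(M+1)$ |
| $\mathfrak k,\ U$ | $so_m,\ \mathbb C^m$ | $so_7,\ \mathbb C^8$ | $G_2,\ \mathbb C^7$ |
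| $\mathfrak m,\ \mathfrak l$ | $so_{m-1},\ so_{m-2}$ | $G_2,\ sl_3$ | $sl_3,\ sl_2$ |
| $h$ | $m-3$ | $4$ | $3$ |
| $\xi$ | $\varepsilon_1$ | $\frac12(1,1,1)$ | $2\alpha_1+\alpha_2$ |
| $\alpha_*$ | $\varepsilon_1-\varepsilon_2$ | $\varepsilon_3$ | $\alpha_1$ |
| $\varpi$ | $\varepsilon_2$ | $\frac13(1,1,-2)$ | $\frac12\alpha_2$ |
| $(\varpi,\varpi)$ | $1$ | $2/3$ | $1/2$ |
| $\gamma$ on $\mathfrak m/\mathfrak l$ | $-1$ on $\mathbb C^{m-2}$ | $e^{\pm2\pi i/3}$ on $\mathbb C^3,(\mathbb C^3)^*$ | $i,-i,-1$ on $\mathbb C^2,\mathbb C^2,\mathbb C$ |
| $\mathsf e$ | $\frac{(m-2)(m-4)}{48}$ | $\frac14$ | $\frac1{12}$ |

Here
$$\mathsf e=\tfrac1{24}\dim\mathfrak m-\tfrac14\textstyle\sum\phi(1-\phi),$$
where the sum runs over the eigenvalues $e^{2\pi i\phi}$ of $\gamma$ on $\mathfrak m$, with $0\le\phi<1$. The table and the formula $c=\frac{k\operatorname{sdim}\mathfrak g}{k+h^\vee}-6k+h^\vee-4$ give
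$$\theta+\alpha_*=2\xi,\qquad(\xi,\theta)=1,\qquad\alpha_*=|\varpi|^2\xi-\varpi,\qquad(\varpi,\rho)=\tfrac12(h-1)|\varpi|^2,\tag{4.1}$$
$$|\rho|^2=2h\mathsf e,\qquad c=3M|\zeta|^2+24\,\mathsf eM/K.\tag{4.2}$$

Let $L^{\mathfrak m}$ be the Sugawara vector of $\mathfrak m$, with central charge $c_{\mathfrak m}=M\dim\mathfrak m/K$. Put $c'=c-c_{\mathfrak m}$. By (4.2), $c'>0$.

**Lemma 4.1.** *After rescaling $u$ by a positive number,*
$$[G_\lambda G]=2(L-L^{\mathfrak m})+\tfrac{c'}3\lambda^2.$$

*Proof.* We work in the universal algebra. By [KW, Theorem 5.1], $[J^a{}_\lambda G^v]=G^{av}$, and
$$S:=\tfrac12G_{(0)}G=r(L-X),$$
with $r\ne0$ and $X$ in the current algebra. The vector $Y=X-L^{\mathfrak m}$ commutes with the $\mathfrak m$-currents, because $S$ and $L-L^{\mathfrak m}$ do. Since $\mathfrak k^{\mathfrak m}=0$, we can write $Y=\sum y_{ab}J^a_{-1}J^b_{-1}\Omega$ with $y$ symmetric.

Apply $G_{(0)}^2=S_{(0)}$ to $G$ and use skew-symmetry. This gives $3S_{(0)}G=2\partial(S_{(1)}G)$. The same identity holds with $L$ or $L^{\mathfrak m}$ in place of $S$, and hence with $Y$. So
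$$Y_{(0)}G=2\sum y_{ab}J^a_{-1}G^{bu}$$
has the form $\partial G^v$. By free generation it must vanish. This means that $y\in S^2\mathfrak m$. Thus $Y$ lies in the current algebra of $\mathfrak m$ and commutes with it, so $2Y=L_0^{\mathfrak m}Y=0$.

Skew-symmetry gives $G_{(1)}G=0$. Applying $L_2$ to $S$ gives $G_{(2)}G=\frac23rc'\Omega$. Since $\frac23rc'=\|G\|^2$, we have $r>0$, and we rescale so that $r=1$. ∎

In any twisted module where $G$ has integer modes, it follows that
$$G_0^2=(L_0-c/24)-(L_0^{\mathfrak m}-c_{\mathfrak m}/24).\tag{4.3}$$

### 4.2 Zero modes in the NS sector

Let $N=L^W(\nu,\ell)$ be unitary. Apply spectral flow by $-\zeta/2$ [Li]. A mode $X_n$ of $\mathfrak t$-weight $\alpha$ acquires the mode number $n+\frac12(\alpha,\zeta)$. The operators $L_0-c/24$ and $G_0$ of the flowed module are
$$H'=H-\tfrac12\zeta_0+\tfrac18M|\zeta|^2=L_0-\tfrac12\zeta_0-\mathsf eM/K,\qquad D=G^{u_+}_{-1/2}+G^{u_-}_{1/2}.$$
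The operator $D$ is Hermitian. The operator $H'$ is bounded below and has finite-dimensional eigenspaces.

The flowed $\mathfrak m$-currents span the $\gamma$-twisted affine algebra $\widehat{\mathfrak m}_\gamma$, which commutes with $D$. The module $N$ is a direct sum of integrable highest weight $\widehat{\mathfrak m}_\gamma$-modules.

The simple roots of $\widehat{\mathfrak m}_\gamma$ are those of $\mathfrak l$ and one more. The extra root is the lowest $\mathfrak l$-weight $-\varpi$ in the smallest positive mode number, which is $|\varpi|^2/2$ [Ka, Chapter 8]. (For $m=5$, $\gamma$ swaps the two factors of $so_4$, and the algebra is $A_1^{(1)}$.) On a level $K$ weight with finite part $x\in\mathfrak t'$, the extra root takes the value
$$\varrho(x)=\tfrac12K|\varpi|^2-(\varpi,x).$$
The Weyl vector has level $h$ and finite part $\rho$. So if $\lambda$ is the $\mathfrak t'$-weight of a singular vector, then $\lambda+\rho$ lies in the open alcove
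$$\mathcal C=\{x\in\mathfrak t':\ x\text{ is strictly }\mathfrak l\text{-dominant and }\varrho(x)>0\}.$$

On such a singular vector, the flowed operator $L_0^{\mathfrak m}$ equals $(\lambda,\lambda+2\rho)/2K$ plus a constant. There is no further linear term because $\mathfrak l$ has no centre. The constant is fixed by $D\Omega=0$ in $V$. By (4.2) and (4.3), on singular vectors we get
$$D^2=H'+\mathsf e-\frac{|\lambda+\rho|^2}{2K}.\tag{4.4}$$

In an integrable module with highest weight $\Lambda$, every weight $\Lambda'$ satisfies $|\Lambda'+\hat\rho|^2\le|\Lambda+\hat\rho|^2$ [Ka, Proposition 11.4]. Since $D^2\ge0$, every joint eigenvalue $(E,\lambda)$ of $(H',\mathfrak t')$ on $N$ therefore satisfies the Dirac inequality
$$E+\mathsf e\ge\frac{|\lambda+\rho|^2}{2K}.\tag{4.5}$$
Equality holds for singular vectors in $\ker D$.

**Lemma 4.2.** *Every $\widehat{\mathfrak m}_\gamma$-singular weight vector in $\ker D$ has $\mathfrak t'$-weight $\nu^\flat$. For $N=V$, the space $\ker D$ is the irreducible $\widehat{\mathfrak m}_\gamma$-module generated by $\Omega$.*

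*Proof.* Let $(E,\lambda)$ be the weight of such a vector, and let $N'$ be the corresponding joint eigenspace. Put $\hat x=\lambda+\rho+K\zeta/2$. By (4.1),
$$(\hat x,\xi)=K/2,\qquad(\hat x,\alpha_*)=\varrho(\lambda+\rho)>0,\qquad(\hat x,\theta)=K-\varrho(\lambda+\rho)<K.$$
So $\hat x$ lies in the open level $K$ alcove of $\mathfrak k$.

Equality holds in (4.5) at $(E,\lambda)$. Hence a mode $X_n$ of weight $\alpha$ kills $N'$ whenever
$$Kn+(\hat x,\alpha)>0.$$
This condition holds for all raising modes of $L$ and of the currents.

For a weight $\alpha$ of $U$ we have $(\hat x,\alpha)\ge-K/2$, with equality only for $\alpha=-\xi$. So the condition also holds for all positive modes of the $G^v$, except $G^{u_-}_{1/2}$. That operator preserves $N'$ and is nilpotent on it.

Thus $N'$ contains a nonzero vector killed by all raising modes. This is the highest weight vector of $N$, so $\lambda=\nu^\flat$.

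For $N=V$ we obtain $\Omega\in N'$. The space $V$ is spanned by monomials in $J_{\le-1}$, $G_{\le-3/2}$ and $L_{\le-2}$ applied to $\Omega$. Each of these modes has $Kn+(\hat x,\alpha)<0$. For a monomial that preserves $N'$, these numbers would have to add up to zero. Hence $N'=\mathbb C\Omega$. ∎

### 4.3 Zero modes in the R sector

In this subsection $\mathfrak g=spo(2|2r+1)$ with $r\ge2$, or $\mathfrak g=G(3)$.

The centralizer $\mathfrak s$ of $\mathfrak t'$ in $\mathfrak m$ is a Cartan subalgebra of both $\mathfrak m$ and $\mathfrak k$. On it, $\gamma$ acts as the reflection fixing $\mathfrak t'$. With respect to $\mathfrak s$, the roots of $\mathfrak m$ are the long roots of $\mathfrak k$. The nonzero weights of $U$ are the short roots, and its zero weight space is $\mathbb Cu$.

Choose positive roots for $\mathfrak m$ using a generic $\mathfrak l$-dominant element of $\mathfrak t'$. They are stable under $\gamma$, so $\rho_{\mathfrak m}\in\mathfrak t'$.

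On an R module, $G_0$ is Hermitian and commutes with the untwisted affine algebra $\widehat{\mathfrak m}$.

**Lemma 4.3.** *Let $N$ be an irreducible unitary R module. Suppose $v\in\ker G_0$ is a nonzero $\widehat{\mathfrak m}$-singular vector of weight $\lambda$, and an $L_0$-eigenvector. Then $N\cong L^W_R(\nu,\ell)$ for some $\ell$, where $\nu$ is the dominant weight of $\mathfrak k$ conjugate to $\lambda$.*

*Proof.* Put $x=\lambda+\rho_{\mathfrak m}$. The derivation of (4.5) applies with $H$, $\mathfrak s$, $\rho_{\mathfrak m}$, $\frac1{24}\dim\mathfrak m$ in place of $H'$, $\mathfrak t'$, $\rho$, $\mathsf e$. So a mode $X_n$ of $\mathfrak s$-weight $\alpha$ kills $v$ whenever
$$Kn+(x,\alpha)+\tfrac12|\alpha|^2>0.$$

By integrability, $|(x,\alpha)|<K$ for all long roots. The same holds for short roots, since they lie in the convex hull of the long ones. Therefore all positive modes kill $v$. So do all zero modes with $\alpha\neq0$ and $(x,\alpha)\ge0$.

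Choose positive roots of $\mathfrak k$ for which $x$ is dominant. Then $v$ is a highest weight vector, and it is also killed by the odd zero mode of weight zero, namely $G_0$. By the PBW theorem, $\langle v,Bv\rangle=0$ for odd $B$. So $N$ is $\mathbb Z/2$-graded, with an even scalar product. The simply connected compact group of $\mathfrak k$ acts on $N$ and conjugates our Borel subalgebra to the standard one. ∎

## 5. The index of the vacuum and its modular transform

We write $\doteq$ for equality up to a nonzero constant factor, and put $l=\dim\mathfrak t'$.

### 5.1 The index

At level $K$, the Weyl group of $\widehat{\mathfrak m}_\gamma$ acts on $\mathfrak t'$ as a reflection group $\mathcal W$ with alcove $\mathcal C$. It is generated by $W_{\mathfrak l}$ and the reflection in $\varrho=0$, which is
$$\sigma(x)=s_\varpi(x)+K\varpi.$$
Here $s_\varpi$ is the linear reflection along $\varpi$.

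In each case of the table, the hyperplane $\varrho=0$ cuts the fundamental alcove of $\mathcal W_0=W_{\mathfrak l}\ltimes KQ^\vee_{\mathfrak l}$ into $\mathcal C$ and $\sigma\mathcal C$. Hence $\mathcal W=\mathcal W_0\sqcup\mathcal W_0\sigma$. Put
$$\Xi_x(\tau,y)=\sum_{w\in\mathcal W_0}\det(w)\,q^{|wx|^2/2K}e^{2\pi i(wx,y)},\qquad y\in\mathfrak t'_{\mathbb C}.$$

Next we define the denominators. Let $\vartheta[s,s'](\tau,w)=\sum_{n\in s+\mathbb Z}q^{n^2/2}e^{2\pi in(w+s')}$, and let $\eta$ be Dedekind's function. For $(a,b)\in\{(-1,0),(-1,\pm1),(0,1)\}$ put
$$\Pi_{a,b}(\tau,y)=\eta(\tau)^l\prod_{(\alpha,\phi)}\left(\frac{\vartheta[\frac12+a\phi,\ \frac12+b\phi](\tau,(\alpha,y))}{\eta(\tau)}\right)^{1/2}.$$
The product runs over the joint eigenvalues $(\alpha,e^{2\pi i\phi})$ of $(\mathfrak t',\gamma)$ on $\mathfrak m/\mathfrak t'_{\mathbb C}$. Dual eigenvalues give proportional factors, and the factor for $(0,-1)$ has no zeros. So the square root can be chosen holomorphic.

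Jacobi's triple product gives three facts.

* Up to a constant, $\Pi_{-1,0}$ is the Weyl–Kac denominator of $\widehat{\mathfrak m}_\gamma$, with prefactor $q^{\mathsf e}e^{2\pi i(\rho,y)}$.
* $\Pi_{-1,\mp1}(\tau,y)\doteq\Pi_{-1,0}(\tau\pm1,y)$.
* In the setting of §4.3, let $\widehat{\mathfrak n}_-$ be the negative part of $\widehat{\mathfrak m}$. Then
$$\Pi_{0,1}\doteq q^{\dim\mathfrak m/24}\,e^{2\pi i(\rho_{\mathfrak m},y)}\det\big(1-\gamma e^{2\pi iy}q^{L_0}\,\big|\,\widehat{\mathfrak n}_-\big).\tag{5.1}$$

We also have the classical law $\vartheta[s,s'](-1/\tau,w/\tau)\doteq\tau^{1/2}e^{\pi iw^2/\tau}\vartheta[s',-s](\tau,w)$, and the Killing form identity $\sum(\alpha,y)^2=2h(y,y)$. For $(a,b)=(-1,1)$ or $(0,1)$, they give
$$\Pi_{-b,a}(-1/\tau,y/\tau)\doteq\tau^{l/2}e^{\pi ih(y,y)/\tau}\,\Pi_{a,b}(\tau,y).\tag{5.2}$$

Define the index of the vacuum by
$$\mathcal I(\tau,y)=\operatorname{Tr}_V\Gamma e^{2\pi iy_0}q^{H'}=q^{M|\zeta|^2/8}\,Z_-(\tau,\ y-\tau\zeta/2).$$
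Since $D$ is odd and Hermitian, only $\ker D$ contributes to this trace. Lemma 4.2 and the Weyl–Kac formula give
$$\mathcal I\doteq\frac{\Xi_\rho-\Xi_{\sigma\rho}}{\Pi_{-1,0}}.\tag{5.3}$$

### 5.2 The modular transform

Put $\delta(x)=\prod_{\alpha>0}\sin(\pi(\alpha,x)/K)$, the product being over the positive roots of $\mathfrak l$.

**Proposition 5.1.** *We have*
$$\Pi_{-1,1}(\tau,y)\,q^{M|\zeta|^2/8}\,\widetilde Z_+\big(\tau,\ y+\tfrac{1-\tau}2\zeta\big)\doteq\sum_{x\in P_{\mathfrak l}}\delta(x)\big(1-e^{2\pi i\varrho(x)}\big)\,q^{|x|^2/2K}e^{2\pi i(x,y)},\tag{5.4}$$
$$\Pi_{0,1}(\tau,y)\,\widetilde Z_-\big(\tau,\ y+\tfrac12\zeta\big)\doteq\sum_{x\in P_{\mathfrak l}}\delta(x)\big(1-e^{-2\pi i(\varpi,x-\rho)}\big)\,q^{|x|^2/2K}e^{2\pi i(x,y)}.\tag{5.5}$$

*Proof.* Put $\tau'=-1/\tau$. From the definitions and the identity $Z_+(\tau',\cdot)\doteq Z_-(\tau'+1,\cdot)$, we get
$$\begin{aligned}q^{M|\zeta|^2/8}\,\widetilde Z_+\big(\tau,\ y+\tfrac{1-\tau}2\zeta\big)&\doteq e^{-\pi iM(y,y)/\tau}\,\mathcal I(\tau'+1,\ y/\tau),\\ \widetilde Z_-\big(\tau,\ y+\tfrac12\zeta\big)&=e^{-\pi iM(y,y)/\tau}\,\mathcal I(\tau',\ y/\tau).\end{aligned}\tag{5.6}$$

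Poisson summation gives, with a constant independent of $v$,
$$\Xi_v(\tau',y/\tau)\doteq\tau^{l/2}e^{\pi iK(y,y)/\tau}\sum_{x\in P_{\mathfrak l}}S(v,x)\,q^{|x|^2/2K}e^{2\pi i(x,y)},$$
where
$$S(v,x)=\sum_{w\in W_{\mathfrak l}}\det(w)\,e^{-2\pi i(wv,x)/K}.$$
By Weyl's denominator formula, $S(\rho,x)\doteq\delta(x)$.

From the table, $w\varpi-\varpi\in Q_{\mathfrak l}^\vee$ for all $w\in W_{\mathfrak l}$. Also $s_\varpi\rho=w_1\rho$ for some $w_1\in W_{\mathfrak l}$, whose determinant is $(-1)^m$, $1$, $-1$ in the three cases. In each case this equals $e^{2\pi i(\varpi,\rho)}$. Hence
$$S(\sigma\rho,x)=e^{-2\pi i(\varpi,x-\rho)}S(\rho,x).$$
Combining this with (5.2), (5.3), (5.6) and $K=M+h$ proves (5.5).

For (5.4), note that $\Xi_v(\tau'+1,\cdot)=e^{\pi i|v|^2/K}\,\Xi_v(\tau',\cdot)$ for $v\in P_{\mathfrak l}$, and that
$$\frac{|\sigma\rho|^2-|\rho|^2}{2K}=\varrho(\rho).$$
So the term $\Xi_{\sigma\rho}$ acquires the additional relative factor $e^{2\pi i\varrho(\rho)}$. Since $\varrho(\rho)-(\varpi,x-\rho)=\varrho(x)$, this proves (5.4). ∎

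## 6. Proof of Theorem A

### 6.1 Extremal NS weights with $(\nu,\alpha_*)>0$

These modules occur at the ends of continuous families, and a Jantzen filtration argument suffices.

By (4.1), the weight $\nu'=\nu-\xi$ is dominant and non-extremal. Consider the Verma module of highest weight $(\nu',\ell)$, with highest weight vector $v$ of norm $1$. Put $w=G^{u_+}_{-1/2}v=Dv$.

The bound $A(k,\nu')$ of [KMP1, §8] is the value of $\ell$ at which $w$ has norm zero. By (4.4), which holds for any singular vector,
$$(w,w)=s:=\ell-A(k,\nu'),\qquad A(k,\nu')=\frac{(\nu',\zeta)}2+\frac{(\nu'^\flat,\ \nu'^\flat+2\rho)}{2K}.\tag{6.1}$$

Regard the Verma module as a free $\mathbb C[s]$-module $\mathbb M$. Since $\xi$ is the highest weight of $U$, every raising mode kills $w$, except that $G^{u_-}_{1/2}w=sv$. Hence $(w,\mathbb M)\subset s\mathbb C[s]$. By invariance, the submodule $\mathbb M'$ generated by $w$ also satisfies $(\mathbb M',\mathbb M)\subset s\mathbb C[s]$.

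On $\mathbb M'$ consider the invariant form $\lim_{s\downarrow0}s^{-1}(\cdot,\cdot)$. It is positive semidefinite by (K1). It vanishes on $\mathbb M'\cap s\mathbb M$, and it gives $w$ norm $1$.

The quotient $\mathbb M'/(\mathbb M'\cap s\mathbb M)$ is a highest weight module whose highest $\mathfrak k$-weight is $\nu$. So $L^W(\nu,\ell')$ is unitary for some $\ell'$. By (K1), $\ell'=A(k,\nu)$.

### 6.2 Extremal NS weights with $(\nu,\alpha_*)=0$

Put $x=\nu^\flat+\rho\in P_{\mathfrak l}$. By (4.1), $(\nu,\xi)=M/2$ and $(\nu,\varpi)=M|\varpi|^2/2$. Hence
$$\varrho(x)=\tfrac12|\varpi|^2\in\{\tfrac12,\tfrac13,\tfrac14\}.$$
Thus $x\in\mathcal C$, so $\delta(x)\ne0$, and $\varrho(x)\notin\mathbb Z$. The coefficient of $e^{2\pi i(x,y)}$ in (5.4) is therefore nonzero.

Substitute Theorem B into the left side of (5.4). By absolute convergence, we may take this Fourier coefficient in $y$ under the integral. So there is a unitary module $N=L^W(\nu',\ell')$ for which $e^{2\pi i(x,y)}$ has a nonzero coefficient in
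$$\Pi_{-1,1}(\tau,y)\,\operatorname{Tr}_Ne^{\pi i\zeta_0}e^{2\pi iy_0}q^{H'}.\tag{6.2}$$

On $N$, the operator $e^{\pi i\zeta_0}$ is a constant times the parity operator times $e^{-2\pi iH'}$. So the trace in (6.2) is proportional to a supertrace at $\tau-1$, and only $\ker D$ contributes. In particular $\ker D\neq0$.

By Lemma 4.2, the point $x'=\nu'^\flat+\rho$ lies in $\mathcal C$. By the Weyl–Kac formula, (6.2) is a multiple of $(\Xi_{x'}-\Xi_{\sigma x'})(\tau-1,y)$. Hence $x\in\mathcal Wx'$. Both points lie in $\mathcal C$, so $x=x'$.

It follows that $\nu'=\nu+j\xi$, where $j=\nu'(\alpha_*^\vee)\ge0$. Since
$$M\ge(\nu',\theta)=M+j,$$
we get $\nu'=\nu$. By (K1), $\ell'=A(k,\nu)$. This finishes the NS sector.

### 6.3 The Ramond sector

For $spo(2|2r)$ and $F(4)$, the result now follows from (K4). So let $\mathfrak g=spo(2|2r+1)$ or $G(3)$.

In these cases $\rho_R$ is the fundamental weight of the short simple root, and $\rho_R(\theta^\vee)=1$. Hence $\nu\in P_M$ is Ramond extremal exactly when it is orthogonal to the short simple root. Such a $\nu$ is conjugate to the following $\lambda\in\mathfrak t'$.

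* For $so_{2r+1}$ we have $\nu=(\nu_1,\dots,\nu_{r-1},0)$ with integers $\nu_i$. Take $\lambda=(0,\nu_1,\dots,\nu_{r-1})$. Here $\rho_{\mathfrak m}=(0,r-1,\dots,1)$.
* For $G_2$ we have $\nu=b\theta$ with an integer $0\le b\le M/2$. Take $\lambda=b\alpha_2$. Here $\rho_{\mathfrak m}=\alpha_2$.

In both cases $\lambda$ is dominant integral for $\mathfrak m$, of level at most $M$. So $x=\lambda+\rho_{\mathfrak m}\in P_{\mathfrak l}$ lies in the open level $K$ alcove of $\mathfrak m$.

Every positive root of $\mathfrak l$ is the restriction of a positive root of $\mathfrak m$, so $\delta(x)\ne0$. Moreover, $(\varpi,x-\rho)$ equals $\nu_1+\frac12$ in the first case and $b+\frac12$ in the second. Thus the coefficient of $e^{2\pi i(x,y)}$ in (5.5) is nonzero.

By Theorem B, there is an irreducible unitary R module $N$ for which $e^{2\pi i(x,y)}$ has a nonzero coefficient in
$$\Pi_{0,1}(\tau,y)\,\operatorname{Tr}_Ne^{\pi i\zeta_0}e^{2\pi iy_0}q^H.\tag{6.3}$$
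The operator $e^{\pi i\zeta_0}$ anticommutes with $G_0$, so only $\ker G_0$ contributes. By (5.1) and the Euler–Poincaré principle, (6.3) is proportional to
$$q^{\dim\mathfrak m/24}\,e^{2\pi i(\rho_{\mathfrak m},y)}\sum_j(-1)^j\operatorname{Tr}\big(e^{\pi i\zeta_0}e^{2\pi iy_0}q^H\ \big|\ H_j(\widehat{\mathfrak n}_-,\ker G_0)\big).$$

The operator $e^{\pi i\zeta_0}$ permutes the $\mathfrak s$-weight spaces by the reflection $\gamma$. So only weights in $\mathfrak t'$ contribute to the trace. Therefore $x-\rho_{\mathfrak m}$ is an $\mathfrak s$-weight of the homology.

By the Garland–Lepowsky theorem [GL], it follows that $x$ is conjugate to $\lambda'+\rho_{\mathfrak m}$ under the level $K$ affine Weyl group of $\mathfrak m$, where $\lambda'$ is the weight of some singular vector in $\ker G_0$. Both points lie in the open alcove, so $\lambda'=\lambda$.

Lemma 4.3 now gives $N\cong L_R^W(\nu,\ell)$. This module is unitary, and $\ell=A_R(k,\nu)$ by (K2). This completes the proof of Theorem A. ∎
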